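# Universality of critical fluctuations and critical slowing down for weakly interacting diffusions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study weakly interacting diffusions on a closed manifold, with arbitrary smooth potentials, at and beyond a phase transition. We show that, at every temperature and for subexponentially long times, the equilibrium dynamics of the empirical measure above the central limit scale is that of a finite-dimensional Langevin diffusion in the Wasserstein metric. We use this to answer a question of Delgadino, Gvalani, Pavliotis and Smith on the universality of Dawson's non-Gaussian critical fluctuations. Every continuous phase transition has a Landau polynomial $U$, of even degree $m\ge4$, and every absolutely continuous scaling limit of the order parameter has density proportional to $e^{-cU}$. When $U$ is positive definite, the fluctuation field has size $N^{-1/m}$, and on the time scale $N^{1-2/m}$ it converges to the Langevin diffusion of $U$. If in addition the steady state is unique, we find the exact asymptotics of the log Sobolev constant and of every eigenvalue of the particle system, and the order of its mixing time.

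## 1. Introduction

A large system of diffusions with mean field interaction is described to leading order by the McKean–Vlasov equation. At high temperature this description is stable. The empirical measure has Gaussian fluctuations of size $N^{-1/2}$, and the $N$ particles relax at a rate independent of $N$. Delgadino, Gvalani, Pavliotis and Smith [16] related these properties to the non-degeneracy of the constant in the logarithmic Sobolev inequality (LSI).

At a continuous phase transition the picture changes. For a double-well potential with quadratic interaction, Dawson [15] showed that the critical fluctuations have size $N^{-1/4}$, evolve on the time scale $N^{1/2}$, and are not Gaussian. Whether non-Gaussian equilibrium fluctuations are universal at continuous phase transitions is posed as an open problem in [16, Remark 3.12]. A companion problem is to determine how the log Sobolev constant degenerates there.

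We treat both problems for general smooth potentials on a closed manifold. Our main tool is a reduction of the particle dynamics to a finite-dimensional diffusion, which requires no assumption on the free energy landscape. At a critical point, the scaling limits of the fluctuations, the spectrum and the log Sobolev constant are determined by a single polynomial, provided it is positive definite. The reduction also describes the motion along a manifold of minimisers beyond the transition.

Critical fluctuations at a fixed time are a classical subject, going back to Ellis and Newman [18], Bolthausen [8], and Ben Arous and Brunaud [6]. Their dynamics has been studied model by model. Besides [15], we mention [14] for mean field spin-flip dynamics and [13] for the Curie–Weiss and Kuramoto models. Critical relaxation rates have likewise been obtained for particular models: the Curie–Weiss Glauber dynamics [17, 21], the $O(n)$ model [5], and the double-well model [24]. Monmarché [25] proves degenerate Łojasiewicz-type inequalities, uniformly in $N$, for a general class of models. Those inequalities concern the entropy per particle, whereas the exact constants below require control of entropies of order one. Beyond the transition, Bertini, Giacomin and Poquet [7] derived the diffusion of the phase in the Kuramoto model. For exponential time scales, which we do not consider, see [2].

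Our starting point is the Hubbard–Stratonovich decomposition of the Gibbs measure, used for the LSI in [3, 4, 25] together with the two-scale method [19]. We also use the arguments for flat-convex energies in [11, 12, 23, 28]. These tools give estimates up to constants. The additional ingredient is Lemma 5.3: varying the auxiliary field acts on the conditional Gibbs measure as an optimal transport of the particles, up to a relative error $N^{-1/2}$. Combined with a corrector, in the manner of homogenisation theory, and with Bochner's formula, this approximately intertwines the two semigroups. The general idea of building effective dynamics from conditional expectations appears in [20].

**Organization of the paper.** Section 2 fixes the setting, and Section 3 states the results. Section 4 analyses the free energy near a phase transition and gives examples. Section 5 contains the estimates on the conditional Gibbs measures. Sections 6–9 prove Theorems 3.1, 3.4, 3.6 and 3.8, respectively.

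## 2. Set up, assumptions, and notation

The following assumption is in force throughout.

**Assumption 2.1.** $\Omega$ is a closed connected Riemannian manifold of dimension $d\geq1$, with normalised volume $dx$. The potentials $V:\Omega\to\mathbb R$ and $W:\Omega^2\to\mathbb R$ are smooth, and $W$ is symmetric.

We fix $\beta_0>0$ and allow the inverse temperature $\beta=\beta_N$ to be any sequence converging to $\beta_0$. All estimates are for $N$ large, with constants $c,C>0$ independent of $N$.

We write $\sigma(f)$ for the action of a distribution $\sigma$ on a function $f$. For a kernel $K$, put $K\star\sigma(x)=\sigma(K(x,\cdot))$ and $K[\sigma]=\sigma(K\star\sigma)$. Let $(e_j)_{j\ge0}$ be an orthonormal eigenbasis of $-\Delta$, with eigenvalues $0=\omega_0<\omega_1\le\cdots$. Fix $s>d/2+2$, and denote the norm of $H^{-s}$ by
$$\|\sigma\|^2=\sum_j(1+\omega_j)^{-s}\sigma(e_j)^2 .$$
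Choose $b$ so that $\sup|f|$ and $\sup|\nabla f|$ are at most $b\|f\|_{H^s}$, and set $c_0=1/(16b^2)$.

### 2.1. The particle system

For $x\in\Omega^N$ let
$$\mu_x=\frac1N\sum_i\delta_{x_i},\qquad H_N(x)=N\mu_x(V)+\frac N2W[\mu_x],\qquad M_N\propto e^{-\beta H_N}dx .$$
The particle system is the diffusion $X_t$ with generator $L=\Delta-\beta\nabla H_N\cdot\nabla$. Its semigroup is $P_t$, its Dirichlet form is $\mathcal E(F)=\int|\nabla F|^2dM_N$, and its empirical measure is $\mu^N_t=\mu_{X_t}$. Unless stated otherwise, $X_0$ has law $M_N$.

The eigenvalues of $-L$ are $0=\lambda_0^N<\lambda^N_1\le\cdots$, and the log Sobolev constant is
$$\lambda^N_{\rm LS}=\inf_F\frac{2\mathcal E(F)}{\operatorname{Ent}_{M_N}(F^2)} .$$
The test functions need not be symmetric. Our time unit differs from that of [16] by a factor $\beta$, and the constant used there is $2\beta^{-1}\lambda^N_{\rm LS}$.

### 2.2. The free energy

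The mean field free energy is
$$\mathcal F(\rho)=\int\rho\log\rho\,dx+\beta\rho(V)+\frac\beta2W[\rho].$$
Its critical points are the *steady states* $\rho\propto e^{-\beta(V+W\star\rho)}$. The Hessian at $\rho$ is the operator $\mathsf H_\rho$ on the mean-zero space $L^2_0(\rho)$ with quadratic form $\rho(h^2)+\beta W[h\rho]$. Its kernel $\mathcal N(\rho)$ is finite-dimensional and consists of smooth functions.

The *velocity potential* of a tangent vector $h\rho$ is the solution $\psi$ of $-\nabla\cdot(\rho\nabla\psi)=h\rho$ with $\int\psi\,dx=0$. The squared *Wasserstein norm* of $h\rho$ is $\rho(|\nabla\psi|^2)$.

### 2.3. Standard inequalities

A probability measure $\mathfrak m$ satisfies LSI$(\lambda)$ if $\lambda\operatorname{Ent}_{\mathfrak m}(F^2)\le2\mathfrak m(|\nabla F|^2)$ for all $F$. Relative entropy is denoted by $\operatorname{Ent}(\cdot|\cdot)$. We use the tensorisation of entropy and the following facts, for which see [1].

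**Theorem A.**

1. LSI$(\lambda)$ implies a spectral gap at least $\lambda$, and $W_1(\mathfrak m',\mathfrak m)^2\le2\lambda^{-1}\operatorname{Ent}(\mathfrak m'|\mathfrak m)$ for all $\mathfrak m'$.
2. (Holley–Stroock) If $\mathfrak m'\le C\mathfrak m$, then $\operatorname{Ent}_{\mathfrak m'}\le C\operatorname{Ent}_{\mathfrak m}$.
3. (Rothaus) A spectral gap $c$ and the inequality $\operatorname{Ent}_{\mathfrak m}(F^2)\le C\mathfrak m(|\nabla F|^2+F^2)$ imply an LSI whose constant depends only on $c$ and $C$.
4. The measure $dx$ satisfies an LSI. A Gaussian of covariance $N^{-1}I$ conditioned on a ball satisfies LSI$(N)$.

Pinelis' inequality [27, Theorem 3.5] gives $\rho^{\otimes N}(\|\mu_x-\rho\|\ge t)\le2e^{-2c_0Nt^2}$ for every probability measure $\rho$. Hence
$$\int e^{c_0N\|\mu_x-\rho\|^2}d\rho^{\otimes N}\le3. \tag{2.1}$$

### 2.4. The effective diffusion

Choose $\kappa>0$ such that $2\beta_0|W[\sigma]|\le\kappa\|\sigma\|^2_{H^{-s-1}}$ for all $\sigma$. Define $\phi:\Omega\to\mathbb R^n$ and a kernel $K$ by
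$$\phi_j=\sqrt\kappa\,(1+\omega_j)^{-(s+1)/2}e_j\quad(1\le j\le n),\qquad K(x,x')=\beta W(x,x')+\phi(x)\cdot\phi(x').$$
Then $|\phi|\le\sqrt\kappa\,b$ for every $n$. Let $B\subset\mathbb R^n$ be the centred open ball of radius $\sqrt\kappa\,b+1$.

By Theorem A there is $\lambda_*>0$, independent of $n$, such that every probability measure proportional to $e^{-f}dx$ with
$$|f|\le2\beta_0(\|V\|_\infty+\|W\|_\infty)+2(\sqrt\kappa\,b+1)^2 \tag{2.2}$$
satisfies LSI$(\lambda_*)$. We now fix $n$ so large that $\alpha:=\kappa/(1+\omega_{n+1})$ satisfies $\alpha\le c_0/2$ and $\alpha b^2\le\lambda_*/2$. For $\beta<2\beta_0$ we have
$$K[\sigma]\ge-\alpha\|\sigma\|^2\qquad\text{whenever }\sigma(1)=0. \tag{2.3}$$

For $z\in\mathbb R^n$ set
$$\Phi(z)=\min_\rho\Big\{\mathcal F(\rho)+\tfrac12|z-\rho(\phi)|^2\Big\}. \tag{2.4}$$
Proposition 4.1 shows that the minimiser $\rho_z$ is unique and that the following objects are well defined. For $p\in\mathbb R^n$, let $\chi_p$ be the velocity potential of $\partial_p\rho_z$. The Wasserstein metric induces the Riemannian metric
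$$G_z(p,p')=\rho_z(\nabla\chi_p\cdot\nabla\chi_{p'})=(\partial_p\rho_z)(\chi_{p'}). \tag{2.5}$$
Let $a(z)=\det(I+\mathsf K_z)^{-1/2}$, where $\mathsf K_z$ is the operator on $L^2_0(\rho_z)$ with quadratic form $K[h\rho_z]$. Put
$$\Gamma(g,g')=\nabla g\cdot G^{-1}\nabla g',\qquad\nu_N\propto\mathbf 1_B\,a\,e^{-N\Phi}dz,\qquad\mathcal D(g)=\frac1N\int\Gamma(g,g)\,d\nu_N .$$

The *effective diffusion* $Z_t$ is the stationary reflected diffusion associated with the Dirichlet form $(\mathcal D,H^1(B))$ on $L^2(\nu_N)$. Its semigroup is $Q_t$, and its generator is
$$Ag=-\Gamma(\Phi,g)+N^{-1}\Delta_ag,\qquad\Delta_ag=a^{-1}\nabla\cdot(aG^{-1}\nabla g). \tag{2.6}$$
Its log Sobolev constant is $\lambda_{\rm LS}(Z)=\inf2\mathcal D(g)/\operatorname{Ent}_{\nu_N}(g^2)$. We write $\|\cdot\|_2$ for the norm of $L^2(M_N)$ or $L^2(\nu_N)$, as appropriate.

## 3. Main results

Our first result makes no assumption on the number or the degeneracy of the steady states.

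**Theorem 3.1 (Finite-dimensional reduction).**

(a) *Fix $l\in\mathbb N$. Let $\Psi^N_1,\dots,\Psi_l^N:H^{-s}\to[-1,1]$ have Lipschitz constants $o(\sqrt N)$, and let $t_N=e^{o(N)}$. Then*
$$\sup_{0\le s_1\le\dots\le s_l\le t_N}\Big|\,\mathbb E\prod_{j=1}^l\Psi^N_j(\mu^N_{s_j})-\mathbb E\prod_{j=1}^l\Psi_j^N(\rho_{Z_{s_j}})\Big|\longrightarrow0 .$$

(b) *We have $C^{-1}\lambda_{\rm LS}(Z)\le\lambda^N_{\rm LS}\le C\lambda_{\rm LS}(Z)$.*

Part (a) is the main assertion. It covers every spatial scale above $N^{-1/2}$, the scale at which the fluctuation field becomes infinite-dimensional. Part (b) follows the method of [3, 4, 25].

### 3.1. Critical fluctuations

**Definition 3.2.** The system is *critical* at $\beta_0$ if, for $\beta=\beta_0$, the free energy has a unique minimiser $\rho_*$ and $k:=\dim\mathcal N(\rho_*)\ge1$.

Every continuous phase transition is critical, by Proposition 4.2. Choose a basis $h=(h_1,\dots,h_k)$ of $\mathcal N(\rho_*)$ such that the vectors $h_j\rho_*$ are Wasserstein-orthonormal. Let $\psi=(\psi_1,\dots,\psi_k)$ be their velocity potentials. The *order parameter* is
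$$\mathbf u(\rho)=(\rho-\rho_*)(\psi)\in\mathbb R^k .$$
By Proposition 4.4 there are an even integer $m\ge4$ and a nonzero homogeneous polynomial $U\ge0$ of degree $m$ such that, at $\beta=\beta_0$,
$$\inf\{\mathcal F(\rho)-\mathcal F(\rho_*):\mathbf u(\rho)=y\}=U(y)+O(|y|^{m+1})\qquad\text{as }y\to0. \tag{3.1}$$
We call $U$ the *Landau polynomial*. The critical scales are
$$\varepsilon_N=N^{-1/m},\qquad\tau_N=N\varepsilon_N^2=N^{1-2/m}.$$

**Assumption 3.3.** The system is critical at $\beta_0$, and $U(y)>0$ for $y\neq0$. Moreover $\beta_N=\beta_0+\gamma/\tau_N$, where $\gamma\in\mathbb R$ is arbitrary if $\rho_*=dx$, and $\gamma=0$ otherwise.

Under this assumption put
$$U_\gamma(y)=U(y)-\frac{\gamma}{2\beta_0}\rho_*\big((y\cdot h)^2\big),\qquad\pi\propto e^{-U_\gamma}dy,\qquad\eta^N_t=\frac{\mu^N_{\tau_Nt}-\rho_*}{\varepsilon_N}.$$

**Theorem 3.4 (Universality of critical fluctuations).**

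(a) *Suppose only that the system is critical at $\beta_0$, and take $\beta=\beta_0$. Then $\sqrt N|\mathbf u(\mu_0^N)|\to\infty$ in probability. If, for some positive numbers $r_N$, the law of $\mathbf u(\mu^N_0)/r_N$ converges along a subsequence to an absolutely continuous probability measure, then its density is proportional to $e^{-cU}$ for some $c>0$. In particular it is not Gaussian.*

(b) *Under Assumption 3.3, $\eta^N$ converges in law in $C([0,\infty);H^{-s})$ to $(Y_t\cdot h)\rho_*$, where $Y$ is the stationary solution in $\mathbb R^k$ of*
$$dY_t=-\nabla U_\gamma(Y_t)\,dt+\sqrt2\,d\mathsf B_t , \tag{3.2}$$
*and $\mathsf B$ is a standard Brownian motion.*

**Remark 3.5.** Part (a) is a static statement of the type found in [6, 8, 18]. The positivity of $U$ required in (b) is automatic when $k=1$. It is also automatic when the isometries preserving $V$ and $W$ act transitively on the unit sphere of $\mathcal N(\rho_*)$. In both cases $U=c|y|^m$ with $c>0$.

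If $U$ has nontrivial zeros, Theorem 3.1 still describes the dynamics, but we do not identify an $N$-independent limit process. We also do not treat non-compact state spaces, such as the one in [15].

### 3.2. Critical slowing down

Let $\lambda_j(\pi)$ be the eigenvalues of $-\Delta+\nabla U_\gamma\cdot\nabla$ on $L^2(\pi)$, and let $\lambda_{\rm LS}(\pi)$ be the log Sobolev constant of $\pi$.

**Theorem 3.6.** *Under Assumption 3.3, suppose that $\rho_*$ is the only steady state at $\beta_0$.*

(a) *For every $j\geq1$,*
$$\lim_{N\to\infty}N^{1-2/m}\lambda^N_{\rm LS}=\lambda_{\rm LS}(\pi)>0,\qquad\lim_{N\to\infty}N^{1-2/m}\lambda_j^N=\lambda_j(\pi).$$

(b) *Uniformly over all initial laws and all $t>0$,*
$$\operatorname{Ent}\big(\operatorname{Law}(X_{1+\tau_Nt})\,\big|\,M_N\big)\le C\,t^{-m/(m-2)}e^{-ct}.$$
*The worst-case total variation mixing time lies between $c\tau_N$ and $C\tau_N$.*

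(c) *For arbitrary initial laws, $\eta^N$ is tight in $C((0,\infty);H^{-s})$. Every limit point has the form $(Y_t\cdot h)\rho_*$, where $Y$ solves (3.2) on $(0,\infty)$.*

**Remark 3.7.** Part (a) is a critical counterpart of [16, Conjecture 1], both sides of which vanish at a critical point. Uniqueness of the steady state cannot be dropped, since a non-minimising steady state forces $\lambda_{\rm LS}^N=O(1/N)$ at $\beta_0$; see [16, Theorem 3.3].

### 3.3. Beyond the transition

When a continuous symmetry is broken, the minimisers typically form a manifold.

**Theorem 3.8.** *Let $\beta=\beta_0$. Suppose that the minimisers of $\mathcal F$ form a compact connected smooth submanifold $\mathcal K\subset H^{-s}$ without boundary, and that $T_\rho\mathcal K=\mathcal N(\rho)\rho$ for every $\rho\in\mathcal K$. Equip $\mathcal K$ with the Wasserstein Riemannian metric.*

*Then the law of $\mu_0^N$ converges to a measure $\pi_{\mathcal K}$ with a smooth positive density on $\mathcal K$. The process $(\mu^N_{Nt})_{t\ge0}$ converges in law in $C([0,\infty);H^{-s})$ to the stationary diffusion on $\mathcal K$ with Dirichlet form $\int|\nabla g|^2d\pi_{\mathcal K}$.*

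If $\mathcal K$ is an orbit of the isometries preserving $V$ and $W$, then $\pi_{\mathcal K}$ is uniform and the limiting generator is the Laplace–Beltrami operator. This extends the equilibrium case of [7] to general potentials.

## 4. Phase transitions

**Proposition 4.1.** *Let $0<\beta<2\beta_0$ and $z\in\mathbb R^n$.*

(a) *The minimiser in (2.4) is the unique solution of $\rho_z\propto\exp(-\beta V+z\cdot\phi-K\star\rho_z)$. For every $\rho$,*
$$\mathcal F(\rho)+\tfrac12|z-\rho(\phi)|^2\ge\Phi(z)+c_0\|\rho-\rho_z\|^2. \tag{4.1}$$

(b) *$\rho_z$ and $\Phi$ are analytic in $(\beta,z)$, while $G$ and $a$ are smooth and positive. The function $\ell_p=\partial_p\log\rho_z$ is the unique solution in $L^2_0(\rho_z)$ of*
$$\ell_p+K\star(\ell_p\rho_z)=p\cdot\phi+\mathrm{const}. \tag{4.2}$$

(c) *We have $\nabla\Phi(z)=z-\rho_z(\phi)$. The map $z\mapsto\rho_z$ is a bijection from the critical points of $\Phi$ onto the steady states, with inverse $\rho\mapsto\rho(\phi)$. It restricts to a bijection between minimisers. At a critical point, $p\mapsto\ell_p$ is an isomorphism from $\ker\nabla^2\Phi(z)$ onto $\mathcal N(\rho_z)$.*

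*Proof.* The functional in (2.4) equals
$$\int\rho\log\rho\,dx+\rho(\beta V-z\cdot\phi)+\tfrac12K[\rho]+\tfrac12|z|^2.$$
By the direct method it has a minimiser, which solves the stated Euler–Lagrange equation. If $\rho_z$ is any solution, the value at $\rho$ minus the value at $\rho_z$ is $\operatorname{Ent}(\rho|\rho_z)+\frac12K[\rho-\rho_z]$. Pinsker's inequality bounds the entropy below by $8c_0\|\rho-\rho_z\|^2$. Together with (2.3), this proves (a).

Since $\|f\rho_z\|^2\le b^2\rho_z(f^2)$, (2.3) gives $I+\mathsf K_z\ge\frac12$. The linearisation of the Euler–Lagrange equation in $C(\Omega)$ is therefore injective. It is a compact perturbation of the identity, so the analytic implicit function theorem applies. The equation itself then gives analyticity with values in every $C^l(\Omega)$, and differentiating it gives (4.2).

The map $p\mapsto\ell_p$ is injective because $1,\phi_1,\dots,\phi_n$ are linearly independent. Hence $G>0$. Smoothness of $G$ follows from elliptic regularity, and smoothness of $a$ follows from that of the kernel of $\mathsf K_z$.

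The formula for $\nabla\Phi$ follows by differentiating (2.4), and the bijections follow from (a). Finally, $\nabla^2\Phi\,p=p-(\ell_p\rho_z)(\phi)$. If this vanishes, then (4.2) says that $\ell_p\in\mathcal N(\rho_z)$. Conversely, any $f\in\mathcal N(\rho_z)$ solves (4.2) with $p=(f\rho_z)(\phi)$, so $f=\ell_p$ and $\nabla^2\Phi\,p=0$. ∎

**Proposition 4.2.** *Let $\rho_*$ be the unique minimiser at $\beta_0$. Suppose that, along some sequence $\beta\to\beta_0$, there are two distinct steady states which both converge weakly to $\rho_*$. Then the system is critical at $\beta_0$.*

*Proof.* Otherwise $\nabla^2\Phi$ is invertible at $z_*=\rho_*(\phi)$. By the implicit function theorem, $\Phi$ then has only one critical point near $z_*$ for $\beta$ near $\beta_0$. This contradicts Proposition 4.1(c). ∎

At a continuous transition in the sense of [9, 10], the hypothesis holds with the flat state and a non-flat minimiser as the two steady states.

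For the rest of this section the system is critical, and $z_*=\rho_*(\phi)$.

**Lemma 4.3 (Normal form).** *Near $z_*$ there are coordinates*
$$(u,v)\in\mathcal O=\{|u|<r,\ |v|<r\}\subset\mathbb R^k\times\mathbb R^{n-k},$$
*depending smoothly on $\beta$ near $\beta_0$, in which*
$$\Phi=\mathrm{const}+f_\beta(u)+\tfrac12|v|^2,\qquad\rho_z=\rho_*+(u\cdot h)\rho_*+O(|u|^2+|v|+|\beta-\beta_0|). \tag{4.3}$$
*Here $f_\beta(u)$ is analytic in $(\beta,u)$, and $f_\beta(0)=0$. At $\beta=\beta_0$ the origin is $z_*$, and there $G$ is block diagonal with $u$-block equal to the identity.*

*Proof.* Choose $p_j\in\ker\nabla^2\Phi(z_*)$ with $\ell_{p_j}=h_j$. These vectors are $G$-orthonormal. Write $z=z_*+\sum u_jp_j+w$, with $w$ in their $G$-orthogonal complement.

The Hessian of $\Phi$ in $w$ is positive definite, so there is an analytic local minimiser $w_\beta(u)$. The mixed Hessian vanishes at $z_*$, so $w_{\beta_0}(u)=O(|u|^2)$. Now apply the Morse lemma with parameters $(\beta,u)$ to the variable $w-w_\beta(u)$. ∎

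**Proposition 4.4.** *The expansion (3.1) holds, with $U$ the lowest nonzero Taylor term of $f_{\beta_0}$. With $\zeta=y\cdot h$ and $\bar\zeta=\zeta^2-\rho_*(\zeta^2)$, the quartic Taylor term is*
$$U_4(y)=\tfrac1{12}\rho_*(\zeta^4)-\tfrac18\big\langle\bar\zeta,\mathsf H_{\rho_*}^{-1}\bar\zeta\big\rangle_{L^2(\rho_*)}, \tag{4.4}$$
*where the inverse is taken on $\mathcal N(\rho_*)^\perp$. Thus $m=4$ and $U=U_4$ unless $U_4\equiv0$.*

*Proof.* Take $\beta=\beta_0$. The analytic function $f_{\beta_0}$ is positive away from $0$, and its Hessian at $0$ vanishes. Its lowest Taylor term $U$ is therefore nonnegative and of even degree $m\ge4$.

Since $(h_i\rho_*)(\psi_j)=\delta_{ij}$, on $\{v=0\}$ we have $\mathbf u(\rho_z)=u+O(|u|^2)$. This map of $u$ is locally invertible, and $\mathcal F(\rho_z)\le\Phi(z)$. The upper bound in (3.1) follows.

For the lower bound, suppose that $\mathbf u(\rho)=y$ and $\mathcal F(\rho)-\mathcal F(\rho_*)\le C|y|^m$. Apply (4.1) with $z=\rho(\phi)$. It shows that $z\to z_*$ as $y\to0$, and that
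$$\mathcal F(\rho)-\mathcal F(\rho_*)\ge f_{\beta_0}(u)+\tfrac12|v|^2+c_0\|\rho-\rho_z\|^2 .$$
Thus $|v|+\|\rho-\rho_z\|=O(|y|^2)$. By (4.3), $u=y+O(|y|^2)$, which gives the lower bound.

For a curve of probability measures $\rho=(1+t\zeta+t^2w+O(t^3))\rho_*$, Taylor's formula gives
$$\mathcal F(\rho)-\mathcal F(\rho_*)=-\tfrac{t^3}6\rho_*(\zeta^3)+t^4\Big[\tfrac12\langle w,\mathsf H_{\rho_*}w\rangle-\tfrac12\langle\bar\zeta,w\rangle+\tfrac1{12}\rho_*(\zeta^4)\Big]+O(t^5).$$
By minimality the cubic form vanishes on $\mathcal N(\rho_*)$, and polarisation gives $\bar\zeta\perp\mathcal N(\rho_*)$. By (3.1) the bracket is at least the quartic Taylor term at $y$. Equality holds for the curve $\rho_z$ with $(u,v)=(ty,0)$. Minimising over $w$ gives (4.4). ∎

**Lemma 4.5.** *Under Assumption 3.3, the functions $U^N(y)=Nf_{\beta_N}(\varepsilon_Ny)$ converge to $U_\gamma$ in $C^1_{\rm loc}$. If $r$ is small enough, then for $|y|<r/\varepsilon_N$,*
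$$\min\{U^N,\ y\cdot\nabla U^N\}\ge c|y|^m-C,\qquad|U^N|+|\nabla U^N|\le C(1+|y|^m). \tag{4.5}$$
*Moreover $\nu_N(\mathcal O^c)\le e^{-cN}$. Under $\nu_N$, the density of $(u/\varepsilon_N,\sqrt Nv)$ converges, locally uniformly and in $L^1$, to that of the product of $\pi$ and a standard Gaussian. All moments of $\sqrt N v$ on $\mathcal O$ are bounded.*

*Proof.* Suppose first that $\rho_*=dx$. Then $V+W\star\rho_*$ is constant, so $\rho_*$ is steady for every $\beta$. Hence $w_\beta(0)=0$ and $\nabla f_\beta(0)=0$. Differentiating (2.4) in $\beta$ gives $\partial_\beta\Phi=\mathrm{const}+\frac12W[\rho_z-\rho_*]$. Also $\beta_0W[\zeta\rho_*]=-\rho_*(\zeta^2)$ for $\zeta\in\mathcal N(\rho_*)$. With $\delta=\beta-\beta_0$, we obtain
$$f_\beta(u)=U(u)-\frac{\delta}{2\beta_0}\rho_*\big((u\cdot h)^2\big)+O\big(|u|^{m+1}+|\delta||u|^3+\delta^2|u|^2\big).$$
For general $\rho_*$ the same expansion holds with $\delta=0$. By analyticity it may be differentiated in $u$.

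Substituting $u=\varepsilon_Ny$ and $\delta=\gamma\varepsilon_N^{m-2}$ gives the convergence of $U^N$ and (4.5). The bound on $\nu_N(\mathcal O^c)$ holds because $z_*$ is the unique minimiser at $\beta_0$. The remaining claims follow from (4.3) by dominated convergence. ∎

**Example 4.6.** Let $\Omega=\mathbb R/2\pi\mathbb Z$ and $V=0$. Let $W=-\sum_{j\ge1}w_j\cos j(x-x')$ be smooth, with $w_1=1$ and $w_j<1/j$ for $j\ge2$.

The dual Lebedev–Milin inequality states that $\int\rho\log\rho\,dx\ge\sum_{j\ge1}|\hat\rho_j|^2/j$. At $\beta_0=2$ it implies that a minimiser has $\hat\rho_j=0$ for $j\ge2$, and the steady state equation then forces $\rho=dx$; compare [26]. Here $h=\sqrt2(\cos x,\sin x)$, and (4.4) gives
$$U_\gamma(y)=\frac{1-2w_2}{16(1-w_2)}|y|^4-\frac\gamma4|y|^2 .$$
Thus all harmonics beyond the second disappear from the critical dynamics.

For the Kuramoto model $W=-\cos(x-x')$, the flat state is the only steady state at $\beta_0=2$ [9]. At $\beta_N=2+\gamma N^{-1/2}$, Theorem 3.6 shows that $\sqrt N\lambda^N_{\rm LS}$ converges to the log Sobolev constant of the measure on $\mathbb R^2$ with density proportional to $\exp(-|y|^4/16+\gamma|y|^2/4)$.

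## 5. The conditional Gibbs measures

Let $\Pi$ be the law of $(x,z)$, where $x\sim M_N$ and $z=\mu_x(\phi)+N^{-1/2}\mathcal G$ with $\mathcal G$ an independent standard Gaussian vector. Uniformly in $x$,
$$\Pi(z\notin B\mid x)\le Ce^{-cN}. \tag{5.1}$$
Let $\tilde\nu_N$ be the law of $z$, and let $M^z$ be the conditional law of $x$, with expectation $\mathbb E^z$. We write
$$\xi=\mu_x-\rho_z,\qquad TF(z)=\mathbb E^zF,\qquad T^*g(x)=\mathbb E[g(z)\mid x].$$

**Lemma 5.1.** *We have $M^z=a_N(z)^{-1}e^{-\frac N2K[\xi]}\rho_z^{\otimes N}$, with $c\le a_N\le3$ and $\mathbb E^z\|\xi\|^4\le CN^{-2}$. Moreover $d\tilde\nu_N/d\nu_N\to1$ uniformly on $B$.*

*Proof.* The equation for $\rho_z$ gives
$$\beta H_N+\tfrac N2|z-\mu_x(\phi)|^2=N\Phi(z)-\sum_i\log\rho_z(x_i)+\tfrac N2K[\xi].$$
This identifies $M^z$ and shows that $\tilde\nu_N\propto a_Ne^{-N\Phi}dz$. Jensen's inequality gives $a_N\ge c$. By (2.3), $e^{-\frac N2K[\xi]}\le e^{c_0N\|\xi\|^2/4}$. Hence (2.1) gives the other two bounds, and shows that this weight is bounded in $L^4(\rho_z^{\otimes N})$.

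Let $z_N\to z$ in $\bar B$. Under $\rho_{z_N}^{\otimes N}$, the field $\sqrt N\xi$ is tight in $H^{-s}$, since its second moment in $H^{-s+1}$ is bounded. By Lindeberg's theorem it converges in law to the centred Gaussian field with covariance $\operatorname{Cov}_{\rho_z}$. Uniform integrability gives $a_N(z_N)\to\det(I+\mathsf K_z)^{-1/2}$, evaluated at $\beta_0$. Thus $a_N/a\to1$ uniformly on $\bar B$, and (5.1) completes the proof. ∎

The next lemma adapts the arguments of [11, 23, 28].

**Lemma 5.2.** *The measures $M^z$, $z\in B$, satisfy an LSI with a constant independent of $z$ and $N$.*

*Proof.* The conditional law $M_i$ of $x_i$ given the other particles has a potential satisfying (2.2). It therefore satisfies LSI$(\lambda_*)$.

*Spectral gap.* Let $L^z=\sum_iL_i$ be the Langevin generator of $M^z$, where $L_i$ acts on $x_i$. Then $\mathbb E^z(L_iF)^2\ge\lambda_*\mathbb E^z|\nabla_iF|^2$. For $i\ne j$, two integrations by parts give
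$$\mathbb E^z[L_iF\,L_jF]=\mathbb E^z\Big[|\nabla_i\nabla_jF|^2+\tfrac1N\nabla_1\nabla_2K(x_i,x_j)(\nabla_iF,\nabla_jF)\Big].$$
The distribution $\sigma(f)=\sum_i\nabla_iF\cdot\nabla f(x_i)$ satisfies $\sigma(1)=0$ and $\|\sigma\|^2\le b^2N|\nabla F|^2$. Summing over $i,j$ and using (2.3), we find
$$\mathbb E^z(L^zF)^2\ge(\lambda_*-\alpha b^2-C/N)\,\mathbb E^z|\nabla F|^2 .$$
Hence the spectral gap is at least $\lambda_*/4$.

*Defective LSI.* Let $P=F^2M^z$ be a probability measure, with one-particle conditional laws $P_i$. Set $\mathsf h=\operatorname{Ent}(P|\rho_z^{\otimes N})$ and $\mathsf k=N\mathbb E_PK[\xi]$. The entropy inequality, (2.1) and (2.3) give $\mathsf k\ge-\frac12\mathsf h-C$.

Expanding $K[\xi]$ in the $i$-th particle shows that $M_i\propto e^{-q_i}\rho_z$, where
$$q_i=(\delta_{x_i}-\rho_z)(K\star\xi)+O(1/N),\qquad\int q_i\,\rho_z(dx_i)=O(1/N).$$
By Jensen's inequality, $\operatorname{Ent}(P_i|M_i)\ge\operatorname{Ent}(P_i|\rho_z)+P_i(q_i)-C/N$. Summing over $i$ and using tensorisation for $\rho_z^{\otimes N}$, we get
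$$\tfrac2{\lambda_*}\mathbb E^z|\nabla F|^2\ge\sum_i\mathbb E_P\operatorname{Ent}(P_i|M_i)\ge\mathsf h+\mathsf k-C .$$
On the other hand,
$$\operatorname{Ent}(P|M^z)=\mathsf h+\tfrac12\mathsf k+\log a_N\le\tfrac32(\mathsf h+\mathsf k)+C.$$
Theorem A(3) concludes the proof. ∎

The following estimate is where the Wasserstein metric enters.

**Lemma 5.3.** *For $z\in B$, $p\in\mathbb R^n$ and $F\in H^1(\Omega^N)$,*
$$\Big|\partial_pTF(z)-\mathbb E^z\sum_i\nabla\chi_p(x_i)\cdot\nabla_iF\Big|\le C|p|\big(\mathbb E^z|\nabla F|^2\big)^{1/2}. \tag{5.2}$$
*Consequently, uniformly in $F$,*
$$\mathcal D(TF)\le(1+o(1))\,\mathcal E(F),\qquad\int_{\{z\in B\}}|F(x)-TF(z)|^2d\Pi\le C\mathcal E(F). \tag{5.3}$$

*Proof.* The definition of $\Pi$ gives $\partial_pTF=\operatorname{Cov}^z(F,N\xi(p\cdot\phi))$. The definition of $\chi_p$ gives
$$\Delta\chi_p+\nabla\log\rho_z\cdot\nabla\chi_p=-\ell_p,\qquad\rho_z(\nabla\chi_p\cdot\nabla K\star\xi)=\xi(K\star(\ell_p\rho_z)).$$
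Using Lemma 5.1 and then (4.2), we obtain
$$-L^z\sum_i\chi_p(x_i)=N\xi(\ell_p)+N\mu_x(\nabla\chi_p\cdot\nabla K\star\xi)=N\xi(p\cdot\phi)+R_p,$$
where $R_p=N\xi(\nabla\chi_p\cdot\nabla K\star\xi)$.

Take the covariance with $F$ and integrate by parts. The left side of (5.2) then equals $|\operatorname{Cov}^z(F,R_p)|$. Since $|R_p|\le C|p|N\|\xi\|^2$, Lemmas 5.1 and 5.2 give (5.2).

Next, $\mathbb E^z\mu_x(|\nabla\chi_p|^2)=G_z(p,p)+O(N^{-1/2}|p|^2)$. By (5.2) and Cauchy–Schwarz,
$$|\partial_pTF|^2\le(1+o(1))\,N\,G_z(p,p)\,\mathbb E^z|\nabla F|^2.$$
Optimising over $p$ and integrating gives the first bound in (5.3). The second is the Poincaré inequality for $M^z$. ∎

## 6. Proof of Theorem 3.1

We first compare the two generators.

**Lemma 6.1.** *For every $\delta>0$, the set of minimisers of $\Phi$ at $\beta_0$ has a neighbourhood $B_\delta\Subset B$ with the following property. For $N$ large, $g\in C_c^\infty(B_\delta)$ and $F$ smooth,*
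$$|\mathcal E(T^*g,F)-\mathcal D(g,TF)|\le C\big(\|Ag\|_2+\delta\,\mathcal D(g)^{1/2}\big)\mathcal E(F)^{1/2}+C\,\mathcal D(g)^{1/2}\|LF\|_2 ,$$
*where $C$ does not depend on $\delta$.*

*Proof.* Let $p(z)=G_z^{-1}\nabla g(z)$. Define the corrected functions
$$\hat g(x,z)=g(z)+\xi(\chi_{p(z)}),\qquad Jg(x)=\mathbb E\,\hat g\big(x,\mu_x(\phi)+N^{-1/2}\mathcal G\big).$$
By Lemma 5.1, $\|Jg-T^*g\|_2\le C\mathcal D(g)^{1/2}$. Replacing $T^*g$ by $Jg$ therefore costs only the last term in the statement.

By (2.5), $\partial_{z_j}g=(\partial_{z_j}\rho_z)(\chi_{p(z)})$. These two terms cancel in $\partial_{z_j}\hat g$, leaving $\partial_{z_j}\hat g=\xi(\partial_{z_j}[\chi_{p(z)}])$. Hence
$$|\nabla_z\hat g|\le C\|\xi\|\,(|\nabla g|+|\nabla^2g|).$$
By the chain rule,
$$\nabla_iJg=\frac1N\,\mathbb E\Big[\nabla\chi_{p(z)}(x_i)+\sum_j\nabla\phi_j(x_i)\,\partial_{z_j}\hat g\ \Big|\ x\Big].$$
Pair this with $\nabla_iF$, sum over $i$ and integrate. Apply (5.2) to the first term, and Cauchy–Schwarz and Lemma 5.1 to the second. This gives
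$$\Big|\mathcal E(Jg,F)-\frac1N\int\Gamma(g,TF)\,d\tilde\nu_N\Big|\le\frac CN\big(\|\nabla g\|_2+\|\nabla^2g\|_2\big)\mathcal E(F)^{1/2}.$$
By Lemma 5.1 and (5.3), replacing $\tilde\nu_N$ by $\nu_N$ costs $o(1)\mathcal D(g)^{1/2}\mathcal E(F)^{1/2}$.

It remains to bound the derivatives of $g$. The Hessian of $\Phi$ is nonnegative at its minimisers. We can therefore choose $B_\delta$ so that $\operatorname{Hess}_G\Phi\ge-\delta^2G$ on $B_\delta$ for large $N$. Bochner's formula for the weighted manifold $(B,G,\nu_N)$ then gives
$$N^2\|Ag\|_2^2\ge\|\operatorname{Hess}_Gg\|_2^2-(N\delta^2+C)\,N\mathcal D(g).$$
There is no boundary term, because $g$ has compact support. For large $N$ it follows that
$$N^{-1}\big(\|\nabla g\|_2+\|\nabla^2g\|_2\big)\le C\big(\|Ag\|_2+\delta\,\mathcal D(g)^{1/2}\big).\qquad∎$$

Call a sequence of functions $F$ on $\Omega^N$ *slow* if it is uniformly bounded and $\mathcal E(F)\to0$. Define slow sequences $g$ on $B$ in the same way, using $\mathcal D$. Slowness is preserved by sums, products, both semigroups, and $T$.

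**Lemma 6.2.** *If $F$ and $g$ are slow and $t_N=e^{o(N)}$, then*
$$\sup_{t\le t_N}\big|\langle Q_tg,TF\rangle_{\nu_N}-\langle g,TP_tF\rangle_{\nu_N}\big|\to0 .$$

*Proof.* Fix $\delta>0$. Take $\theta\in C_c^\infty(B_\delta)$ with $0\le\theta\le1$ and $\theta=1$ near the minimisers. Then $\nu_N(\theta\ne1)\le e^{-c_\delta N}$. In this proof $s\in(0,t)$ is a time variable. Set $g_s=\theta Q_sg$ and $F_s=P_sF$. These functions are smooth, and
$$\partial_sg_s=Ag_s-r_s,\qquad r_s=(A\theta)Q_sg+\tfrac2N\Gamma(\theta,Q_sg).$$

The spectral theorem gives
$$\int_0^\infty\mathcal D(Q_sg)\,ds\le C,\qquad\int_0^\infty\|AQ_sg\|_2^2\,ds\le\mathcal D(g),\qquad\|AQ_sg\|_2\le\frac Cs,$$
and the analogous bounds for $P_sF$. Since $r_s$ is supported in the closure of $\{0<\theta<1\}$,
$$\|r_s\|_{L^1(\nu_N)}\le C_\delta e^{-c_\delta N/2},\qquad\|r_s\|_2^2\le C_\delta\big(e^{-c_\delta N}+N^{-1}\mathcal D(Q_sg)\big).$$
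Hence, uniformly in $t\le t_N$ and for large $N$,
$$\int_0^t\big(\mathcal D(g_s)+\mathcal E(F_s)\big)ds\le C,\qquad\int_0^t\big(\|Ag_s\|_2^2+\|LF_s\|_2^2+\|r_s\|_{L^1}\big)ds=o(1),$$
with $C$ independent of $\delta$. Put
$$D(s)=\mathcal E(T^*g_s,F_{t-s})-\mathcal D(g_s,TF_{t-s})-\langle r_s,TF_{t-s}\rangle_{\nu_N}.$$
Lemma 6.1 and Cauchy–Schwarz in time yield $\int_0^t|D(s)|\,ds\le C\delta+o(1)$.

Let $I(s)=\langle g_s,TF_{t-s}\rangle_{\nu_N}$, and let $\tilde I(s)$ be the same pairing with respect to $\tilde\nu_N$. Let $\iota_N=\sup_B|d\tilde\nu_N/d\nu_N-1|$, which tends to zero. Since $T^*$ is the adjoint of $T$ for $\tilde\nu_N$, we have
$$|I-\tilde I|\le C\iota_N,\qquad|I'(s)-D(s)|\le\frac{C\iota_N}{t-s},\qquad|\tilde I'(s)-D(s)|\le\frac{C\iota_N}{s}.$$
The last two errors come from $\|LF_{t-s}\|_2$ and $\|AQ_sg\|_2$, respectively.

Integrate $I'$ over $(0,t/2)$ and $\tilde I'$ over $(t/2,t)$. This gives $|I(t)-I(0)|\le C\delta+o(1)$. Removing $\theta$ from $I(0)$ and $I(t)$ costs $o(1)$, and $\delta$ is arbitrary. ∎

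*Proof of Theorem 3.1(a).* For slow sequences write $F\sim g$ if $\int_{\{z\in B\}}|F(x)-g(z)|^2d\Pi\to0$. By (5.3) this is equivalent to $\|TF-g\|_2\to0$. The relation is preserved by products, and it implies $M_N(F)-\nu_N(g)\to0$.

It is also preserved by time evolution. Indeed, for any sequence $t\le t_N$, the function $w=TP_tF-Q_tTF$ is slow. By Lemma 6.2,
$$\|w\|_2^2=\langle w,TP_tF\rangle_{\nu_N}-\langle Q_tw,TF\rangle_{\nu_N}\to0 .$$
Since $Q_t$ is a contraction, $F\sim g$ implies $P_tF\sim Q_tg$.

The map $x\mapsto\mu_x$ is $bN^{-1/2}$-Lipschitz into $H^{-s}$, and $z\mapsto\rho_z$ is Lipschitz on $B$. Therefore $F_j=\Psi_j^N(\mu_x)$ and $g_j=\Psi_j^N(\rho_z)$ are slow, and $F_j\sim g_j$ by Lemma 5.1. By induction,
$$F_1P_{s_2-s_1}\big(F_2P_{s_3-s_2}(\cdots F_l)\big)\sim g_1Q_{s_2-s_1}\big(g_2Q_{s_3-s_2}(\cdots g_l)\big)$$
for arbitrary $N$-dependent ordered times in $[0,t_N]$. Integrating and using the Markov property proves the claim. ∎

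*Proof of Theorem 3.1(b).* Suppose that $\mathfrak m_\vartheta\propto e^{\vartheta\cdot S}\mathfrak m$ satisfies LSI$(\lambda)$ and that $S$ is $D$-Lipschitz. Then $\nabla_\vartheta\mathfrak m_\vartheta(F^2)=\operatorname{Cov}_{\mathfrak m_\vartheta}(F^2,S)$, and Theorem A(1) gives
$$\big|\nabla_\vartheta\sqrt{\mathfrak m_\vartheta(F^2)}\big|^2\le D^2\lambda^{-2}\,\mathfrak m_\vartheta(|\nabla F|^2). \tag{6.1}$$

Condition $\Pi$ on $\{z\in B\}$. Its marginals are then comparable to $M_N$ and $\nu_N$, so Theorem A(2) allows us to pass between them. Given $F$, set $g=\sqrt{T(F^2)}$ and decompose the entropy by conditioning on $z$. Lemma 5.2 and (6.1), with $D=C\sqrt N$, give
$$\operatorname{Ent}_{M_N}(F^2)\le C\mathcal E(F)+C\operatorname{Ent}_{\nu_N}(g^2),\qquad\mathcal D(g)\le C\mathcal E(F),\qquad\|g\|_2\le C\|F\|_2. \tag{6.2}$$

Conversely, given $g$, set $F^2=\mathbb E[g^2\mid x,\,z\in B]$ and condition on $x$. Use Theorem A(4), and (6.1) with $\vartheta=\mu_x(\phi)$ and $D=\lambda=N$. This gives
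$$\operatorname{Ent}_{\nu_N}(g^2)\le C\mathcal D(g)+C\operatorname{Ent}_{M_N}(F^2),\qquad\mathcal E(F)\le C\mathcal D(g).$$

Thus $1+1/\lambda^N_{\rm LS}$ and $1+1/\lambda_{\rm LS}(Z)$ are comparable. Both log Sobolev constants are also bounded above. To see this, test the Poincaré inequalities with $e_1(x_1)$ and $z_1$. Their variances are at least $c$ and $c/N$, by conditioning on the other particles and on $x$, respectively. ∎

## 7. Proof of Theorem 3.4

*Proof of Theorem 3.4(a).* Under $\Pi$ we have $z\to z_*$ in probability, and $|v|+\|\xi\|=O_{\mathbb P}(N^{-1/2})$. By (4.3),
$$\mathbf u(\mu_x)=u+O(|u|^2)+O_{\mathbb P}(N^{-1/2}).$$
On $\mathcal O$, the density of $u$ is proportional to $(\hat a(u)+o(1))e^{-Nf_{\beta_0}(u)}$, for a continuous positive function $\hat a$. Since $0\le f_{\beta_0}\le C|u|^m$, this density is at most $CN^{k/m}e^{-Nf_{\beta_0}}$. In particular,
$$\Pi(|u|\le\delta N^{-1/m})\le C\delta^k.$$
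Hence $\sqrt N|u|\to\infty$ in probability, and $\mathbf u(\mu_x)=u+o_{\mathbb P}(|u|)$. This proves the first claim.

Now suppose that $\mathbf u(\mu_x)/r_N$, and hence $u/r_N$, has an absolutely continuous limit. Then $r_N\to0$, and $c_N=Nr_N^m$ is bounded away from zero. Locally uniformly, the density of $u/r_N$ is at most $Cc_N^{k/m}e^{-c_N(U+o(1))}$.

If $c_N\to\infty$ along a subsequence, the limit is carried by the null set $\{U=0\}$, which is impossible. So $c_N\to c\in(0,\infty)$ along a subsequence. The formula for the density then shows that the limit is proportional to $e^{-cU}$. ∎

The next lemma is also used in Section 9.

**Lemma 7.1.** *Let $0<\varepsilon_N\le1$ be any sequence with $\tau_N=N\varepsilon_N^2\to\infty$, and let $\bar\rho\in H^{-s}$. Let $E\subset H^{-s}$ be a finite-dimensional subspace or a compact submanifold. Let $\mathcal A$ be a smooth diffusion operator on $E$ whose martingale problem on $C_c^\infty(E)$ is well posed. Suppose that measurable maps $y_N:B\to E$ satisfy:*

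(i) *under $\nu_N$, $y_N$ converges in law, and $\varepsilon_N^{-1}(\rho_z-\bar\rho)-y_N(z)\to0$ in probability;*

(ii) *for each $g\in C_c^\infty(E)$ there are $g_N\in C_c^\infty(B)$ such that $g_N-g\circ y_N$ and $\tau_NAg_N-(\mathcal Ag)\circ y_N$ tend to zero in $L^1(\nu_N)$.*

*Then $\varepsilon_N^{-1}(\mu^N_{\tau_Nt}-\bar\rho)$ converges in law in $C([0,\infty);H^{-s})$ to the $\mathcal A$-diffusion started from the limit law in (i).*

*Proof.* Denote the rescaled process by $\eta^N$. Its one-time laws converge by (i) and Lemma 5.1.

For tightness we use the forward–backward decomposition of Lyons and Zheng [22]. Apply Itô's formula to $\mu^N$ and to its time reversal, which has the same law, and subtract. This writes $2(\mu^N_t-\mu^N_{t'})$ as the difference of two martingale increments in $H^{-s}$, each with quadratic variation at most $C|t-t'|/N$. The Burkholder–Davis–Gundy inequality gives
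$$\mathbb E\|\eta_t^N-\eta^N_{t'}\|^4\le C\varepsilon_N^{-4}\big(\tau_N|t-t'|/N\big)^2=C|t-t'|^2.$$
Hence $\eta^N$ is tight.

Let $\eta$ be a subsequential limit. Since $\varepsilon_N^{-1}=o(\sqrt N)$, Theorem 3.1(a) and (i) show that the finite-dimensional distributions of $y_N(Z_{\tau_Nt})$ converge to those of $\eta$. The process
$$g_N(Z_{\tau_Nt})-\int_0^t\tau_NAg_N(Z_{\tau_Nt'})\,dt'$$
is a martingale. Test its increments against bounded continuous functions of $y_N(Z)$ at finitely many earlier times. By (ii), stationarity and dominated convergence, the resulting identities pass to the limit. Thus $\eta$ solves the martingale problem for $\mathcal A$. ∎

*Proof of Theorem 3.4(b).* Identify $E=\mathcal N(\rho_*)\rho_*$ with $\mathbb R^k$. Take $\bar\rho=\rho_*$ and $\mathcal A=\Delta-\nabla U_\gamma\cdot\nabla$. The martingale problem is well posed because $y\cdot\nabla U_\gamma\ge-C$. Put $y_N=u/\varepsilon_N$ on $\mathcal O$ and $y_N=0$ elsewhere. Condition (i) follows from (4.3) and Lemma 4.5.

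For (ii) we must remove the effect of the fast variable $v$ on the drift of $u$. Define the matrix $S(u)=\Gamma(u,v)\Gamma(v,v)^{-1}\big|_{v=0}$, and set $\bar u=u-S(u)v$. Lemma 4.3 gives $S(u)=O(|u|+|\beta-\beta_0|)$. By construction, $\Gamma(\bar u,v)=O(|v|)$.

On a region $|u|\le C\varepsilon_N$, both $\Gamma(\bar u,u)$ and $\Gamma(\bar u,\bar u)$ equal $I+O(\varepsilon_N+|v|)$, and $\bar u/\varepsilon_N=y_N+O(|v|)$. By (2.6) and (4.3),
$$A\bar u=-\Gamma(\bar u,u)\nabla f_\beta(u)-\Gamma(\bar u,v)v+O(N^{-1}).$$
Therefore
$$N\varepsilon_NA\bar u=-\big(I+O(\varepsilon_N+|v|)\big)\nabla U^N(y_N)+O\big(\varepsilon_N(1+N|v|^2)\big).$$

For $g\in C_c^\infty(\mathbb R^k)$, set $g_N=\theta(v)\,g(\bar u/\varepsilon_N)$, where $\theta$ is a smooth cutoff supported in $\{|v|<r\}$ and equal to $1$ near $0$. If $r$ is small, then $|u|\le C\varepsilon_N$ on the support of $g_N$. Near $\{v=0\}$,
$$\tau_NAg_N=\nabla g(\bar u/\varepsilon_N)\cdot N\varepsilon_NA\bar u+\nabla^2g(\bar u/\varepsilon_N):\Gamma(\bar u,\bar u).$$
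The remaining region has exponentially small measure, and $\tau_NAg_N$ is polynomially bounded there. Condition (ii) now follows from Lemma 4.5, and Lemma 7.1 applies. ∎

## 8. Proof of Theorem 3.6

We keep the notation $y_N$ from the last proof, and set $q=m/(m-2)$.

**Lemma 8.1.** *For all large $N$, all $\delta\in(0,1]$ and all $F$,*
$$\operatorname{Ent}_{M_N}(F^2)\le C(1+\delta\tau_N)\,\mathcal E(F)+C\delta^{-q}\|F\|_2^2. \tag{8.1}$$

*Proof.* By (6.2) it suffices to prove the same inequality for $(\nu_N,\mathcal D)$. Bounded changes of the density or the metric only affect $C$.

Take smooth functions with $\theta_1^2+\theta_2^2=1$, where $\theta_1$ is compactly supported in $\mathcal O$ and equals $1$ near $z_*$. The entropy is subadditive, being convex and homogeneous of degree one. Also $\mathcal D(\theta_ig)\le2\mathcal D(g)+CN^{-1}\|g\|_2^2$, and $\tau_N\le N$. We may therefore treat separately functions that vanish near $z_*$ and functions supported in $\mathcal O$.

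In both cases we use the following bound. Let $e^{-S}$ be a probability density on $B$ or on an open subset of $\mathbb R^k$, and in the latter case let $g$ have compact support. If $\int g^2e^{-S}=1$, then
$$\operatorname{Ent}_{e^{-S}}(g^2)\le C+C\|\nabla g\|_{L^2(e^{-S})}+C\int(|S|+|\nabla S|)\,g^2e^{-S}. \tag{8.2}$$
Indeed, with $w=g^2e^{-S}$ the left side is $\int w\log w+\int Sw$. Jensen's and Sobolev's inequalities give $\int w\log w\le C\|w\|_{W^{1,1}}$.

*Step 1: $g$ vanishes near $z_*$.* Since the steady state is unique, $|\nabla\Phi|\ge c$ on the support of $g$. On $\partial B$ we have $z\cdot\nabla\Phi=|z|^2-z\cdot\rho_z(\phi)>0$. The divergence theorem gives
$$\int_Bg^2(N|\nabla\Phi|^2-\Delta\Phi)\,e^{-N\Phi}\le2\int_Bg\,\nabla g\cdot\nabla\Phi\,e^{-N\Phi}.$$
Thus $\|\nabla g\|_2\ge cN$ when $\|g\|_2=1$. Applying (8.2) with $|S|+|\nabla S|\le CN$, we get
$$\operatorname{Ent}_{\nu_N}(g^2)\le C\|\nabla g\|_2\le C\mathcal D(g).$$

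*Step 2: $g$ is supported in $\mathcal O$.* In the variables $(y,v)=(u/\varepsilon_N,v)$, the restriction of $\nu_N$ to $\mathcal O$ is comparable to a product measure. Its factors are $\pi_N\propto e^{-U^N}dy$ and a Gaussian conditioned on a ball, which satisfies LSI$(N)$. Moreover $\|\nabla_yg\|_2^2\le C\tau_N\mathcal D(g)$. By tensorisation it suffices to show, for compactly supported $g(y)$ with $\pi_N(g^2)=1$, that
$$\operatorname{Ent}_{\pi_N}(g^2)\le C\delta\,\pi_N(|\nabla g|^2)+C\delta^{-q}. \tag{8.3}$$

Put $\mathsf M=\pi_N(|y|^mg^2)$ and $\mathsf D=\pi_N(|\nabla g|^2)^{1/2}$. Integration by parts gives
$$\pi_N\big((y\cdot\nabla U^N-k)g^2\big)=2\pi_N(g\,y\cdot\nabla g).$$
By (4.5), $c\mathsf M\le C+2\mathsf M^{1/m}\mathsf D$, so $\mathsf M\le C+C\mathsf D^{m/(m-1)}$. By (8.2) and (4.5), the entropy obeys the same bound. Young's inequality gives (8.3). ∎

Step 2 also applies to $\pi$ itself. The bound on $\mathsf M$ shows that $H^1(\pi)$ embeds compactly in $L^2(\pi)$, so the spectrum is discrete and $\lambda_1(\pi)>0$. Then (8.3) and Theorem A(3) give $\lambda_{\rm LS}(\pi)>0$.

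Write $F_N\rightsquigarrow g$ if $F_N(x)-g(y_N(z))\to0$ in $\Pi$-probability. The law of $y_N$ converges to $\pi$ in total variation. Hence this convergence implies convergence in law, jointly for any finite family of such sequences.

**Lemma 8.2.** *Suppose that $\|F_N\|_2^2+\tau_N\mathcal E(F_N)\le C$. Then $F_N^2\log(e+F_N^2)$ is uniformly integrable. Along a subsequence, $F_N\rightsquigarrow g$ for some $g\in H^1(\pi)$ with*
$$\pi(|\nabla g|^2)\le\liminf\tau_N\mathcal E(F_N).$$

*Proof.* Let $g_N=TF_N$, viewed as a function of $(y,\bar v)=(u/\varepsilon_N,\sqrt Nv)$. On compact sets, Lemma 4.3 gives
$$\frac{\tau_N}N\Gamma(g_N,g_N)\ge(1-o(1))|\nabla_yg_N|^2+c\tau_N|\nabla_{\bar v}g_N|^2 .$$
By (5.3), Lemma 4.5 and Rellich's theorem, a subsequence of $g_N$ converges in $L^2_{\rm loc}$ and weakly in $H^1_{\rm loc}$. The limit $g$ is independent of $\bar v$ because $\tau_N\to\infty$. Lower semicontinuity gives $g\in L^2(\pi)$ and the stated energy bound. The second estimate in (5.3) gives $F_N\rightsquigarrow g$.

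For uniform integrability, let $F_N^R=(|F_N|-R)_+$. By (8.1) with $\delta=1$, the entropies of $F_N^2$ are bounded. Hence $\sup_N\|F^R_N\|_2\to0$ as $R\to\infty$. Applying (8.1) to $F^R_N$, with $R$ large, gives
$$\int(F_N^R)^2\log_+(F^R_N)^2\,dM_N\le C(\tau_N^{-1}+\delta)+C\delta^{-q}\|F_N^R\|_2^2+\|F^R_N\|_2 .$$
Up to a constant, the left side bounds the integral of $F_N^2\log(e+F_N^2)$ over $\{|F_N|>2R\}$. Let $N\to\infty$, then $R\to\infty$, then $\delta\to0$. ∎

*Proof of Theorem 3.6(a).* *Upper bounds.* For $g\in C_c^\infty(\mathbb R^k)$, take $F_N=g(\mathbf u(\mu_x)/\varepsilon_N)$. Then $F_N\rightsquigarrow g$, and
$$\tau_N|\nabla F_N|^2=\sum_{i,j=1}^k\partial_ig\,\partial_jg\ \mu_x(\nabla\psi_i\cdot\nabla\psi_j).$$
Since $\mu_x\to\rho_*$ in probability, $\tau_N\mathcal E(F_N)\to\pi(|\nabla g|^2)$. The $L^2$ norms and entropies also converge. By the density of $C_c^\infty$ and the min–max principle,
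$$\limsup\tau_N\lambda_j^N\le\lambda_j(\pi),\qquad\limsup\tau_N\lambda^N_{\rm LS}\le\lambda_{\rm LS}(\pi).$$

*Lower bound for the eigenvalues.* Pass to a subsequence realising $\liminf\tau_N\lambda_j^N$, and apply Lemma 8.2 to the first $j+1$ orthonormal eigenfunctions. By uniform integrability their limits are orthonormal. Each unit vector in the span of these limits has energy at most $\liminf\tau_N\lambda^N_j$. The min–max principle gives $\lambda_j(\pi)\le\liminf\tau_N\lambda_j^N$.

*Lower bound for the log Sobolev constant.* It suffices to show that
$$\limsup\operatorname{Ent}_{M_N}(F_N^2)\le2/\lambda_{\rm LS}(\pi)$$
whenever $F_N\ge0$ and $\tau_N\mathcal E(F_N)=1$. Write $F_N=c_N+w_N$ with $c_N=M_N(F_N)$. The result for $\lambda_1^N$ shows that $\|w_N\|_2$ is bounded. Along a subsequence, $c_N\to c\in[0,\infty]$ and $w_N\rightsquigarrow w$, where $\pi(w)=0$ and $\pi(|\nabla w|^2)\le1$.

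If $c<\infty$, uniform integrability gives
$$\operatorname{Ent}_{M_N}(F_N^2)\to\operatorname{Ent}_\pi((c+w)^2)\le2/\lambda_{\rm LS}(\pi).$$

If $c=\infty$, let $\Theta(t)=(1+t)^2\log(1+t)^2-(1+t)^2+1$. Then $\Theta(t)=2t^2+O(t^3)$ near $0$, and $0\le\Theta(t)\le Ct^2\log(e+t^2)$ for $t\geq-1$. By the variational formula for entropy and uniform integrability,
$$\operatorname{Ent}_{M_N}(F_N^2)\le\int c_N^2\,\Theta(w_N/c_N)\,dM_N\longrightarrow2\pi(w^2)\le\frac2{\lambda_1(\pi)}\le\frac2{\lambda_{\rm LS}(\pi)}.\qquad∎$$

*Proof of Theorem 3.6(b).* Let $\mathsf h(t)=\operatorname{Ent}(\operatorname{Law}(X_t)|M_N)$. We first show that $\mathsf h(1)\le CN$. Since $|\nabla H_N|^2\le CN$, Girsanov's theorem bounds by $CN$ the entropy of $X_1$ relative to the driftless system with the same initial law. The heat kernel of $\Omega$ at time $1$ is bounded and $|H_N|\le CN$. The driftless system therefore has density at most $e^{CN}$ with respect to $M_N$ at time $1$, which proves the claim.

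If $F_t^2$ is the density of $X_t$ with respect to $M_N$, then $\mathsf h'=-4\mathcal E(F_t)$. Let $C_1$ be the constant in (8.1). While $t\ge1$ and $\mathsf h\ge2C_1$, choose $\delta=(2C_1/\mathsf h)^{1/q}$. Since $\mathsf h\le CN$ and $N^{1/q}=\tau_N$, we have $\delta\tau_N\ge c$. Thus (8.1) gives
$$\mathsf h'\le-c\,\tau_N^{-1}\,\mathsf h^{1+1/q}.$$
It follows that $\mathsf h(1+\tau_Nt)\le C(1+t^{-q})$. For $t\ge1$, part (a) gives exponential decay, and the entropy bound follows.

Pinsker's inequality gives the upper bound on the mixing time. Testing against an eigenfunction shows that the worst-case total variation distance at time $t$ is at least $\frac12e^{-\lambda_1^Nt}$. This gives the lower bound. ∎

*Proof of Theorem 3.6(c).* Fix $t_0>0$. By (b), the densities $F_N$ of $X_{\tau_Nt_0/2}$ with respect to $M_N$ are uniformly integrable. Tightness on $[t_0,\infty)$ therefore follows from tightness of the stationary process.

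The density at time $\tau_Nt_0$ is approximated in $L^1$, uniformly in $N$ as $R\to\infty$, by $P_{\tau_Nt_0/2}(F_N\wedge R)$. For fixed $R$, these functions satisfy the hypothesis of Lemma 8.2, by the spectral theorem. Approximate their subsequential limit in $L^1(\pi)$ by a bounded continuous function $g$. Along the subsequence, the density at time $\tau_Nt_0$ is then as close as we wish in $L^1$ to $g(\mathbf u(\mu_x)/\varepsilon_N)$.

By Theorem 3.4(b), any limit law of $(\eta^N_{t_0+t})_{t\ge0}$ is thus a total variation limit of measures with density $g(Y_0)$ relative to the stationary limit law. Such densities form a closed subspace of $L^1$. Hence the limit is the law of $(Y_t\cdot h)\rho_*$ for a solution $Y$ of (3.2). ∎

## 9. Proof of Theorem 3.8

The map $\rho\mapsto\rho(\phi)$ on $\mathcal K$ has the smooth left inverse $z\mapsto\rho_z$. By Proposition 4.1 and (2.5), it identifies $\mathcal K$ isometrically with the manifold of minimisers of $\Phi$ in $(B,G)$. The tangent spaces of this manifold are the kernels of $\nabla^2\Phi$.

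Use tubular coordinates $(y,v)$, where $y\in\mathcal K$ and $v$ is a $G$-normal vector at $y$. The gradient of $\Phi$ has the form
$$G^{-1}\nabla\Phi=S_yv+O(|v|^2).$$
Here $S_y$ is positive definite on the normal space, and the vector field $S_yv$ is tangent to the fibres.

By Laplace's method, the tubular neighbourhood carries all but an exponentially small part of $\nu_N$. On it, $\nu_N(|v|^3)=O(N^{-3/2})$, and the law of $y$ converges to a measure $\pi_{\mathcal K}$ with a smooth positive density. Extend $y$ by a constant outside this neighbourhood. Then condition (i) of Lemma 7.1 holds with $\varepsilon_N=1$, $\bar\rho=0$, $E=\mathcal K$ and $y_N=y$.

For (ii), let $g\in C^\infty(\mathcal K)$. Since $g(y)$ is constant on the fibres,
$$\Gamma(\Phi,g(y))=\mathsf q_y(v)+O(|v|^3)$$
for a quadratic form $\mathsf q_y$ depending smoothly on $y$. With a cutoff $\theta$ equal to $1$ near $\mathcal K$, define
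$$\bar g=\theta\cdot\Big(g(y)-\int_0^\infty\mathsf q_y(e^{-tS_y}v)\,dt\Big).$$
The derivative of the integral along $S_yv$ is $\mathsf q_y(v)$. Hence $\Gamma(\Phi,\bar g)=O(|v|^3)$, and (2.6) gives
$$NA\bar g-(\Delta_a\bar g)(y,0)\longrightarrow0\qquad\text{in }L^1(\nu_N).$$

Set $\mathcal Ag=(\Delta_a\bar g)|_{\mathcal K}$. For $f\in C^\infty(\mathcal K)$ with extension $\bar f$, the symmetry of $A$ gives
$$\int f\,\mathcal Ag\,d\pi_{\mathcal K}=-\lim_{N\to\infty}\int\Gamma(\bar f,\bar g)\,d\nu_N=-\int\nabla f\cdot\nabla g\,d\pi_{\mathcal K}.$$
The last equality holds because the normal derivatives of $\bar f$ and $\bar g$ vanish on $\mathcal K$. Thus $\mathcal A$ is the generator of the stated Dirichlet form, and Lemma 7.1 completes the proof. ∎
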